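\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cm}{\mathrm{cm}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\begin{center}
{\bf\Large The exact rate of strong approximation for the empirical process under strong mixing, with application to dynamical systems}
\vskip12pt
Claude. Autonomous unpublished manuscript
\end{center}

{\it Key words}: strong approximation, empirical process, Kiefer process, strong mixing, Lindeberg method, intermittent maps.

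{\it Mathematics Subject Classification}: 60F17, 60G10, 37E05.

\begin{center}{\bf Abstract}\end{center}

We show that the empirical process of a stationary sequence in $\mathbb R^d$ can be approximated by a Kiefer process with almost sure error $o(n^{1/p})$ as soon as its strong mixing coefficients satisfy $\sum k^{p-2}\alpha(k)<\infty$. This holds for every $p>2$ and every $d$, with no logarithmic loss and no assumption on the marginal law or on the limiting covariance. The condition is sharp. Unbounded marks are allowed under the quantile condition of Merlev\`ede and Rio, and geometric mixing gives a polylogarithmic error. We apply the result to intermittent maps.

\section{Introduction}

Koml\'os, Major and Tusn\'ady (1975, 1976) proved two kinds of approximation theorems for i.i.d.\ observations. Partial sums with a moment of order $p>2$ can be coupled with Gaussian sums up to $o(n^{1/p})$, and the empirical process can be coupled with a Kiefer process up to $O(\log^2n)$. Both are special cases of the marked empirical process
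\begin{equation}\label{defS}
S_n(t)=\sum_{i=1}^n\big(W_i\I_{Y_i\le t}-\E(W_i\I_{Y_i\le t})\big),\qquad t\in\mathbb R^d,
\end{equation}
where $\le$ is the coordinatewise order. When $(Y_i,W_i)$ is stationary, with strong mixing coefficients $\alpha(n)$, one asks for which $(a_n)$ there is a Kiefer process $K$ such that
\begin{equation}\label{goal}
\max_{k\le n}\sup_t|S_k(t)-K(t,k)|=o(a_n)\quad\text{almost surely.}
\end{equation}

Consider first partial sums ($Y_i$ constant). Merlev\`ede and Rio (2012) singled out the condition
\begin{equation}\label{MR}
\sum_{k\ge0}(k+1)^{p-2}\int_0^{\alpha(k)}Q_{|W_0|}^p(u)\,du<\infty,
\end{equation}
where $Q_{|W_0|}$ is the quantile function of $|W_0|$. They conjectured that for $p\le4$ it gives the rate $n^{1/p}$ up to logarithms, and they proved this for $p\le3$. Exponents $p\le4$ are treated under other hypotheses by Shao and Lu (1987), Dedecker, Doukhan and Merlev\`ede (2012) and Dedecker, Merlev\`ede and Rio (2023). Berkes, Liu and Wu (2014) reached all $p>2$, but for functions of i.i.d.\ sequences.

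Less is known for the empirical process ($W_i=1$). Berkes and Philipp (1977), Yoshihara (1979) and Philipp and Pinzur (1980) obtained errors $n^{1/2}(\log n)^{-\lambda}$ under strong mixing; Yoshihara needs $\alpha(n)=O(n^{-a})$ with $a>3$. Dedecker, Merlev\`ede and Rio (2013) suggested that $a>1$ should suffice, and obtained an error $n^{1/2-\varepsilon}$ under a $\beta$-type dependence condition. The closest earlier result is that of the same authors (2014). For absolutely regular sequences in $\mathbb R^d$ with $\beta(n)=O(n^{1-p})$ and $p\in]2,3]$, they get $n^{1/p}$ times a power of $\log n$. See Cattaneo, Masini and Underwood (2026) for a recent comparison of coupling methods.

Our main result, Theorem \ref{main}, states that (\ref{MR}) implies (\ref{goal}) with $a_n=n^{1/p}$, for all $p>2$ and all $d$. Thus uniformity in $t$ costs nothing, in the hypothesis or in the rate. In comparison with the theorem of 2014, the restriction $p\le3$, the logarithmic factor and the assumption of absolute regularity are all removed.

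Let us describe the proof. Under strong mixing, a block of high dimension cannot in general be replaced by an independent copy. We use instead a covariance inequality in Hilbert spaces, and derive from it a coupling which does not depend on the dimension (Proposition \ref{coupling}). It is obtained by the Lindeberg method, with cumulants of high order. These cumulants are not treated as errors: each step absorbs them by a small displacement of the Gaussian part of the path. The main point is to bound them in terms of the limiting covariance, which may be arbitrarily degenerate (Lemma \ref{key}). This coupling loses logarithms. To remove them, we extract from the sequence its rare large clusters, and approximate the clusters of each size on a grid of their own.

Several ingredients come from elsewhere. Conditional couplings on dyadic intervals and the Lindeberg method are used in the papers of Merlev\`ede and Rio and of Dedecker, Merlev\`ede and Rio quoted above. A Lindeberg scheme with a transport inequality at each step is due to Zhai (2018) for independent vectors. Lemma \ref{local} is a tensor form of the cumulant estimates in Saulis and Statulevi\v cius (1991). Lemma \ref{HJ} is a Hamilton--Jacobi argument in the spirit of Bobkov, Gentil and Ledoux (2001), and Lemma \ref{cluster} adapts the stopping argument of Hoffmann-J\o rgensen. The factorization (\ref{embed}) is standard in discrepancy theory (Matou\v sek, Nikolov and Talwar (2020)).

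Section 2 contains the statements and Section 3 the application to intermittent maps. The proofs are in Section 4, except that of the coupling, which forms the Appendix.

\section{Definitions and main result}

Let $(Y_i,W_i)_{i\in\mathbb Z}$ be a strictly stationary sequence in $\mathbb R^d\times\mathbb R$. The probability space is enlarged whenever necessary. Put $\alpha(\mathcal A,\mathcal B)=\sup_{A\in\mathcal A,B\in\mathcal B}|\p(A\cap B)-\p(A)\p(B)|$, $\alpha(0)=1$ and, for $n\ge1$,
$$\alpha(n)=\alpha\big(\sigma(Y_i,W_i:i\le0),\ \sigma(Y_i,W_i:i\ge n)\big).$$

\begin{Definition}
For $V\ge0$, let $Q_V(u)=\inf\{z\ge0:\p(V>z)\le u\}$. On $[0,1[$, set $Q=1\vee Q_{|W_0|}$, $\alpha^{-1}(u)=\min\{k:\alpha(k)\le u\}$ and $R=\alpha^{-1}Q$. Define
$$\Psi(z)=\frac1z\int_0^1Q\,\I_{R>z}\,du,\qquad \Lambda_p=\sup_{z>0}z^p\Psi(z),$$
$$M_p=\int_0^1R^{p-1}Q\,du=(p-1)\int_0^\infty z^{p-1}\Psi(z)\,dz .$$
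Note that $1\le\Lambda_p\le M_p$.
\end{Definition}

\begin{Definition}
Let $\Gamma(t,t')=\sum_{k\in\mathbb Z}\Cov(W_0\I_{Y_0\le t},W_k\I_{Y_k\le t'})$. A Kiefer process is a centered Gaussian process $K(t,s)$, $t\in\mathbb R^d$, $s\ge0$, with covariance $(s\wedge s')\Gamma(t,t')$, whose paths are continuous for the pseudometric $|s-s'|+\sum_c|F_c(t_c)-F_c(t'_c)|$. Here $F_1,\dots,F_d$ are the marginal distribution functions of $Y_0$.
\end{Definition}

Given such a process, write $\mathcal D_n=\max_{k\le n}\sup_t|S_k(t)-K(t,k)|$.

\begin{Theorem}\label{main}
Let $p>2$ and assume that $\Lambda_p<\infty$. Then the series $\Gamma$ converges absolutely, and the following holds.
\begin{enumerate}
\item If $M_p<\infty$, there is a Kiefer process such that $\mathcal D_n=o(n^{1/p})$ a.s.
\item For any $\varepsilon>0$, there is a Kiefer process such that
$$\mathcal D_n=O\big((n\log n)^{1/p}(\log\log n)^{(1+\varepsilon)/p}\big)\quad\text{a.s.}$$
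\item If $W_i=1$ and $\alpha(n)=O(e^{-cn})$ for some $c>0$, there is a Kiefer process such that $\mathcal D_n=O((\log n)^{d+10})$ a.s.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Unless $W_0=0$ a.s., the condition $M_p<\infty$ is equivalent to (\ref{MR}). For $W_i=1$ it reads $\sum k^{p-2}\alpha(k)<\infty$, while $\Lambda_p<\infty$ reads $\alpha(k)=O(k^{1-p})$. We do not claim that the power of $\log n$ in Item 3 is optimal.
\end{Remark}

\begin{Remark}
Item 1 is sharp already for $d=1$ and $W_i=1$. Let $(Y_i)$ be the stationary sequence which keeps a uniformly distributed value during a random time $\tau$ and then starts afresh, where $\tau$ is aperiodic, independent of the value, and $\E\tau^2<\infty$. If $\E\tau^p<\infty$, the coupling of renewal processes (Lindvall (1979)) gives $M_p<\infty$. If $\E\tau^p=\infty$, then by the Borel--Cantelli lemma $S_n(\cdot)$ has a jump larger than $n^{1/p}$ for infinitely many $n$, whereas $K$ is continuous. So in this family the condition $M_p<\infty$ is necessary and sufficient.
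\end{Remark}

Items 1 and 2 follow from an inequality for fixed $n$. Let
$$\varphi(z)=\min(z^{p+1},z^2),\qquad \Delta_n(x)=n\int_0^\infty\Psi(z)\,\varphi(z/x)\,\frac{dz}z .$$

\begin{Theorem}\label{finite}
Let $p>2$. There are positive constants $C,\eta,n_0$, depending only on $p$ and $d$, with the following property. Let $n\ge n_0$ be a power of $2$. Assume that $\E|W_0|\le1$, $\Lambda_p\le(\log n)^p$ and $n^{1/p}/\log n\le x\le n^{1/p}\log n$. Let $\Pi$ consist of finitely many of the $(Y_i,W_i)$, $i\le0$. Then there is a Kiefer process, independent of $\Pi$, such that
$$\p(\mathcal D_n>Cx)\le C\Delta_n(x)+Cn^{-\eta}.$$
\end{Theorem}

\section{Application to dynamical systems}

For $\gamma\in]0,1/2[$, let $T_\gamma$ be the map of Liverani, Saussol and Vaienti (1999), equal to $x(1+2^\gamma x^\gamma)$ on $[0,1/2[$ and to $2x-1$ on $[1/2,1]$. Let $\nu$ be its absolutely continuous invariant probability. The sequence $Y_i=T_\gamma^i$ on $([0,1],\nu)$ is not strongly mixing, but Theorem \ref{finite} applies to its discretizations.

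\begin{Theorem}\label{dyn}
For any $\gamma\in]0,1/2[$ and $\varepsilon>0$, there is a Kiefer process for $Y_i=T_\gamma^i$, $W_i=1$, such that almost surely
$$\max_{k\le n}\sup_{t\in[0,1]}\Big|\sum_{i=1}^k\big(\I_{T_\gamma^i\le t}-\nu([0,t])\big)-K(t,k)\Big|=O\big((n\log n)^\gamma(\log\log n)^{(1+\varepsilon)\gamma}\big).$$
\end{Theorem}

The error obtained by Dedecker, Merlev\`ede and Rio (2013) was $n^{1/2-c}$ for $c<(1-2\gamma)^2/22$. Integrating against $df$, we get the rate of Theorem \ref{dyn} for the Birkhoff sums of every function $f$ of bounded variation, with a single coupling. For one such $f$, Merlev\`ede and Rio (2012) had the exponent $\max(\gamma,1/3)$ and a factor $(\log n)^{1/2}$. For one H\"older observable, Cuny, Dedecker, Korepanov and Merlev\`ede (2020) proved the rate $o(n^\gamma(\log n)^{\gamma+\varepsilon})$ and showed that $o((n\log n)^\gamma)$ can fail.

\section{Proofs}

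The constant $C$ may change at each occurrence. We write $|\cdot|$ for Euclidean norms, including the Hilbert--Schmidt norm of tensors. Couplings are composed in the usual way: given $U$ and a joint law for $(U,V)$, we realize $V$ as a function of $U$ and of a new independent uniform variable.

By Lemma 2 of Merlev\`ede, Peligrad and Utev (1997), random variables $U,V$ in a separable Hilbert space satisfy
\begin{equation}\label{cov}
|\E\langle U,V\rangle-\langle\E U,\E V\rangle|\le18\int_0^{\alpha(\sigma(U),\sigma(V))}Q_{|U|}Q_{|V|}\,du .
\end{equation}
Since $1\le Q\le R$, and since $u<\alpha(k)$ implies $R(u)>k$, we have
\begin{equation}\label{conseq}
\alpha(k)\le\Lambda_pk^{1-p},\quad \sum_{i\ge k}\int_0^{\alpha(i)}Q^2\le\int QR\,\I_{R>k}\le C\Lambda_pk^{2-p},\quad \int_0^\rho QR\le C\Lambda_p\rho^{1-2/p}.
\end{equation}
For the last bound, split according to whether $R>\rho^{-1/p}$. In particular $\Gamma$ converges absolutely. We also use two Gaussian facts.

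\smallskip\noindent
(G1) A centered Gaussian process on $[0,1]^{d+1}$ with $\E(Z_u-Z_v)^2\le V|u-v|^\kappa$ has a continuous version, and $\|\sup_{|u-v|\le\rho}|Z_u-Z_v|\|_4\le CV^{1/2}\rho^{\kappa/4}$. This follows from Dudley's entropy bound.

\smallskip\noindent
(G2) Let $T^1,T^2$ be centered Gaussian random walks with step covariances such that $\|\Sigma_1-\Sigma_2\|_\op\le\epsilon$. Let $\mathcal U$ be a subset of the unit ball with $N|\mathcal U|\le e^L$, $L\ge1$. The walks can be coupled so that $\max_{k\le N,u\in\mathcal U}|\langle u,T^1_k-T^2_k\rangle|\le C\sqrt{N\epsilon L}$ outside probability $e^{-L}$. Indeed, they have the same law after addition of independent walks with covariances $\epsilon I$ and $\Sigma_1-\Sigma_2+\epsilon I$.

\medskip\noindent{\bf Reduction to a grid.}
We may assume that $W_i\ge0$: replace $(Y_i,W_i)$ by $((Y_i,\I_{W_i>0}),|W_i|)$, and note that the old $S_n(t)$ is the new $S_n(t,1)-2S_n(t,0)$. We may also assume that the coordinates of $Y_0$ are uniform on $]0,1[$. For this, apply the randomized probability integral transform with independent auxiliary variables, which does not increase $\alpha(n)$.

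Let $F(t)=\E(W_0\I_{Y_0\le t})$. By (\ref{cov}) and (\ref{conseq}), $|F(t)-F(t')|$ and the variance of $K(t,1)-K(t',1)$ are at most $C\Lambda_p|t-t'|^{1-2/p}$. So continuous Kiefer processes exist.

A grid of order $D=2^b$ is a product of subsets of $[0,1]$ with $D$ points each, all containing $1$. We use the following \emph{monotonicity bound}, for product grids which also contain $0$. If a process $\mathcal S$ is nondecreasing in each variable, then $\sup|\mathcal S-\E\mathcal S-Z|$ is at most the maximum over the grid, plus the largest oscillations of $\E\mathcal S$ and of $Z$ over a cell.

Let $\mathcal T$ be the regular grid containing $0$, of order $D\in[n^c,2n^c[$. Choose $c=c(p)$ large. By (G1), outside probability $1/n$, the oscillations of $nF$ and of all $K(\cdot,s)$, $s\le n$, over the cells are at most $1$. Hence it is enough to approximate $S_k(t)$ for $t\in\mathcal T$.

Given a grid of order $D$, identify a point $y$ with the index in $\{1,\dots,D\}^d$ of the smallest grid point above it. Each index lies in $\lambda=(1+\log_2D)^d$ dyadic boxes. Let $\Phi(y)$ be $\lambda^{-1/2}$ times the vector of the indicators of all dyadic boxes. For a grid point $t$, the set $[0,t]$ is a disjoint union of at most $\lambda$ boxes. Therefore
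\begin{equation}\label{embed}
|\Phi(y)|=1,\qquad \I_{y\le t}=\lambda\langle u_t,\Phi(y)\rangle\quad\text{for some $u_t$ with }|u_t|\le1 .
\end{equation}
From now on $\Phi,\lambda,u_t$ refer to $\mathcal T$. We put $X_i=W_i\Phi(Y_i)-\E(W_i\Phi(Y_i))$ and $\mathbf C=\sum_k\E(X_0\otimes X_k)$.

\subsection{Proof of Theorem \ref{finite}}

Write $A\lesssim B$ for $A\le C(\log n)^CB$. Call a quantity negligible if it is at most $Cn^{-\eta}$ for some $\eta>0$. All constants depend on $p$ and $d$ only, and $n$ is large. Let $m$ be the power of $2$ in $[x^{3/2},2x^{3/2}[$, let $j_0$ be the least integer with $2^{j_0}\ge(\log n)^{d+8}$, and put
$$N=n/m,\qquad y=x2^{-j_0},\qquad y_0=x^{1-1/(10p)} .$$
Note that $n\lesssim x^p\lesssim n$ and $|X_i|\le1+W_i$. The \emph{weight} of a set $B$ of integers is $\sum_{i\in B}(1+W_i)$. For an interval $I$, let $s(I,z)$ be the least weight of a set $B\subset I$ such that
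$$\max_k\Big|\sum_{i\in I\setminus B,\ i\le k}X_i\Big|\le z .$$

\begin{Lemma}\label{cluster}
If $1\le|I|\le m$ and $z\ge1$, then $\p(s(I,y_0)>Cz)\le C|I|(\Psi(z)+z^{-2p})$.
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{cluster}.}
Let $u$ be the Lebesgue measure of $\{R>z\}$. If $u=1$, then $\Psi(z)\ge1/z$ and Markov's inequality suffices. Otherwise $R(u)\le z$ by right continuity. Then $k=[z/Q(u)]\ge\alpha^{-1}(u)\ge1$, so that $\alpha(k)/k\le2uQ(u)/z\le2\Psi(z)$. Moreover $\sum_I(W_i-Q(u))_+\le z$ outside probability $|I|\Psi(z)$. In that case every subinterval of length at most $2k$ has weight at most $5z$.

Suppose that $z\le n^3$, and fix a large integer $r_0=r_0(p)$. Call an interval quiet if all its initial partial sums of the $X_i$ have norm at most $y_0/r_0$. By (\ref{cov}), (\ref{conseq}) and the Rademacher--Menshov inequality, an interval of length at most $m$ fails to be quiet with probability at most $\pi\lesssim m/y_0^2$. Thus $\pi\le x^{-1/3}$, and $\pi^{r_0}\le z^{-2p}$ if $r_0$ is large enough.

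Let $\pi_r$ be the largest probability, over intervals $I'\subset I$, that $I'$ cannot be partitioned into at most $r$ quiet intervals and at most $r-1$ intervals of length at most $2k$. Then $\pi_1\le\pi$. Cut $I'$ into pieces of length $k$. Let $E_j$ be the event that the norm of the running sum first exceeds $y_0/r_0$ in the $j$th piece. On $E_j$, the first $j+1$ pieces form one quiet interval and one interval of length at most $2k$. The remaining pieces are separated from $E_j$ by a gap $k$. The $E_j$ are disjoint, so $\pi_r\le\pi\pi_{r-1}+|I|\alpha(k)/k$. Hence $\pi_{r_0}\le z^{-2p}+2r_0|I|\Psi(z)$. We conclude by taking for $B$ the union of the short intervals.

If $z>n^3$, repeat the argument, calling an interval quiet if its weight is at most $z$. Now $\pi\le2m/z\le z^{-1/2}$, and we take $B=I$. $\diamond$

\medskip\noindent{\bf Step 1. Light and heavy parts.}
Let $I_k=](k-1)m,km]$, $\omega_k=(Y_i,W_i)_{i\in I_k}$ and $s_k=s(I_k,2y_0)$. Let $B_k$ be a minimizing set, chosen by a fixed rule from $\omega_k$. Put
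$$A_k=\{s_k>y\},\qquad h_k=\I_{A_k}\sum_{i\in B_k}X_i,\qquad l_k=\sum_{i\in I_k}X_i-h_k,\qquad \xi_k=\frac{l_k-\E l_k}{4y}.$$
Then $|h_k|\le s_k\I_{A_k}$ and $|l_k|\le2y_0+s_k\I_{A_k^c}$, so $|\xi_k|\le1$. Lemma \ref{cluster} gives
\begin{equation}\label{mom}
\p(s_0>z)\lesssim mz^{-p},\qquad N\E(s_0^q\I_{A_0})\lesssim x^q\ \text{ for fixed }q\in[0,p[,\qquad \E|l_0|\le4y_0 .
\end{equation}
It also gives
$$\beta:=N\E\varphi(s_0/x)\le C\Delta_n(x)+Cnx^{-p-1}.$$
It is therefore enough to obtain a failure probability $C\beta$, up to negligible terms. We may assume that $\beta\le1$.

Split $I_1$ into its first $[x^{5/4}]$ points $I'$ and the rest $I''$. Then $s_1\le s(I',y_0)+s(I'',y_0)$. By Lemma \ref{cluster} and the mixing between $I_0$ and $I''$,
$$N\p(s_0\wedge s_1>y_0)\lesssim N\big(x^{5/4}y_0^{-p}+m^2y_0^{-2p}+\alpha([x^{5/4}])\big)\lesssim x^{-1/10}.$$
So $N\p(O)$ is negligible, where $O=A_0\cap\{s_{-1}\vee s_1>y_0\}$. Moreover,
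\begin{equation}\label{neigh}
\text{on }A_0\setminus O,\quad |l_{-1}|,|l_0|,|l_1|\le3y_0\ \text{ and neither $A_{-1}$ nor $A_1$ occurs.}
\end{equation}
Consequently the numbers $a$ and $b$ of Proposition \ref{coupling} satisfy $Na\lesssim nm^{-p}$ and $Nb\lesssim y_0/y+N\p(O)+1/N$. Both are negligible.

\medskip\noindent{\bf Step 2. Classes of heavy blocks.}
Block $k$ is of class $0$ if $s_k>x$. For $1\le j\le j_0$, it is of class $j$ if $g_j/2<s_k\le g_j$, where $g_j=2^{1-j}x$. Let $A_k^j$ be the corresponding event. Define positive measures and nondecreasing processes by
$$\mu_k^j=\I_{A_k^j}\sum_{i\in B_k}(W_i\delta_{Y_i}+\delta_0),\qquad H^j(t,k)=\sum_{i=1}^k\mu_i^j([0,t]).$$
The mass of $\mu_k^j$ is $s_k\I_{A_k^j}$. The operator $\mathcal Lf(t)=f(t)-(1+F(t))f(0)$ has norm at most $3$ for the supremum norm, and for $t\in\mathcal T$,
\begin{equation}\label{dec}
S_{km}(t)=4y\lambda\langle u_t,\xi_1+\dots+\xi_k\rangle+\sum_{j=0}^{j_0}\mathcal L(H^j-\E H^j)(t,k).
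\end{equation}

We shall approximate $H^j-\E H^j$ by a centered Gaussian process $Z^j$ on $[0,1]^d\times[0,N]$ with covariance $(s\wedge s')\Cov(\mu_0^j([0,t]),\mu_0^j([0,t']))$. The measure $N\E(s_0\mu_0^j)$ has mass $v_j=N\E(s_0^2\I_{A_0^j})$, and its marginals have no atom in $]0,1]$. Reparametrize each coordinate by an increasing homeomorphism, depending on $j$, so that these marginals have density at most $2v_j$ on $]0,1]$. Divide time by $N$. In these coordinates $Z^j$ satisfies (G1) with $V=Cv_j$ and $\kappa=1$. In particular $\|\sup|Z^j|\|_4\le Cv_j^{1/2}$.

For $j\ge1$, put $\nu_j=N\p(A_0^j)$ and $m_j=2^{j(p+1)}$. Then $v_j\le\nu_jg_j^2$ and $\sum\nu_j/m_j\le\beta\le1$. Call $j\ge1$ \emph{active} if $\nu_j\ge1/m_j$. For active $j$, let $D_j$ be the power of $2$ in $[m_j^6,2m_j^6[$. Since $D_j\lesssim1$, it divides $N$. Let $\mathcal T_j$ be the product of the spatial grid of order $D_j$ which contains $0$ and is regular in the new coordinates, and of the times $1/D_j,2/D_j,\dots,1$. Let $\Phi_j$ be the map (\ref{embed}) for $\mathcal T_j$, in dimension $d+1$. Set
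$$z_k(\omega_k)=\Big(g_j^{-1}\int\Phi_j(\cdot,k/N)\,d\mu_k^j\Big)_{j\text{ active}} .$$
This vector has norm at most $1$ and vanishes outside $A_k$.

Apply Proposition \ref{coupling} with $\mathcal U=\{u_t:t\in\mathcal T\}$ and $L=[C\log n]$. We suppose for the moment that $\Pi$ only involves indices $i\le-Lm$. We obtain a Gaussian walk $T$ with step covariance $\Sigma_0$ and i.i.d.\ blocks $\omega'_k$, such that $T$, $\omega'$ and $\Pi$ are independent. Outside negligible probability,
\begin{equation}\label{light}
4y\lambda\max_{k\le N,\,t\in\mathcal T}|\langle u_t,\xi_1+\dots+\xi_k-T_k\rangle|\le Cy(\log n)^{d+8}\le Cx,
\end{equation}
and $\sum z_k(\omega_k)-\sum z_k(\omega_k')$ equals a difference of two standard Gaussian vectors. Let $H'^j$ be defined as $H^j$, with $\omega'$ in place of $\omega$. By (\ref{embed}) and a union bound, for active $j$,
\begin{equation}\label{HH}
\max_{\mathcal T_j}|H^j-H'^j|\le Cg_jj^{d+3/2}\quad\text{outside a further probability }m_j^{-2}.
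\end{equation}

\medskip\noindent{\bf Step 3. Approximation of the heavy parts.}
We construct independent $Z^0,\dots,Z^{j_0}$, from $\omega'$ and new randomness only, such that
\begin{equation}\label{heavy}
\sup|H^j-\E H^j-Z^j|\le C(j+1)^{d+8}2^{-j}x\qquad(0\le j\le j_0)
\end{equation}
outside probability $C\beta$ plus a negligible term. If $j$ is not active, we take $Z^j$ independent of everything else.

\emph{Class $0$.} We have $H^0=0$ outside probability $\beta$. Also $\E H^0\le\beta x$ and $\p(\sup|Z^0|>x)\le Cv_0/x^2\le C\beta$.

\emph{Inactive $j\ge1$.} Two or more of the $N$ blocks are of class $j$ with probability at most $\nu_j^2+N\p(O)+N\sum_{i\ge1}\alpha(im)$, and the last two terms are negligible. Also $\E H^j\le g_j$ and $\p(\sup|Z^j|>g_j)\le C\nu_j^2$. Since $\nu_j^2\le\nu_j/m_j$, these classes satisfy the claim.

\emph{Active $j$.} Consider a random walk with $D_j$ steps. Each step is $0$ with probability $1-\nu_j/D_j$, and otherwise has the law of $\mu_0^j$ given $A_0^j$. Take these walks independent for different $j$. On the grids $\mathcal T_j$, their joint law is within total variation distance $N\p(A_0)^2+\sum\nu_j^2/D_j$ of that of the $H'^j$. To see this, compare both families with independent compound Poisson processes, using Le Cam's inequality. The first term is negligible, and $\nu_j^2/D_j\le m_j^{-4}$.

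Embed the steps of the $j$th walk by (\ref{embed}) for the spatial part of $\mathcal T_j$, center them and divide by $2g_j$. Apply Proposition \ref{coupling} to each walk separately, with $a=b=0$ and $L=[Cj]$. The total covariance of the $D_j$ embedded steps differs from that of $N$ independent embedded copies of $\mu_0^j$ by at most $g_j^2\nu_j^2/D_j\le g_j^2$, and the means agree. So (G2) and (\ref{HH}) give independent processes $Z^j$ with $\max_{\mathcal T_j}|H^j-\E H^j-Z^j|\le Cg_jj^{d+8}$, each class adding $Cm_j^{-2}$ to the failure probability.

Add the time $0$ to the grid. Over a cell, $\E H^j$ oscillates by at most $C\nu_jg_j/D_j\le Cg_j$. By (G1), $Z^j$ oscillates by at most $g_j$ over every cell, outside probability $C\nu_jD_j^{-1/2}\le Cm_j^{-2}$. The monotonicity bound now gives (\ref{heavy}), because $m_j^{-2}\le\nu_j/m_j$ for active $j$.

\medskip\noindent{\bf Step 4. The covariance, and conclusion.}
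By (\ref{dec}), (\ref{light}) and (\ref{heavy}), the array $(S_{km}(t))_{k\le N,t\in\mathcal T}$ is within $Cx$ of a Gaussian array independent of $\Pi$. This array is distributed as $(\lambda\langle u_t,T'_k\rangle)$, where $T'$ is a walk with step covariance
$$\Sigma'=16y^2\Sigma_0+\sum_j\Cov(h_0\I_{A_0^j}).$$
The array $(K(t,km))$ has the same form, with step covariance $m\mathbf C=\sum_k\Cov(l_0+h_0,l_k+h_k)$. Use (\ref{cov}) and (\ref{conseq}) for the terms with $|k|\ge2$. For the others use (\ref{neigh}), the bound $\E|l_0|\le4y_0$, the disjointness of the $A_0^j$, and the bound on $\Sigma_0$ in Proposition \ref{coupling}. We get
$$\|m\mathbf C-\Sigma'\|_\op\lesssim m^{3-p}+y^2a+y_0\E|h_0|+(\E|h_0|)^2+\E\Big(\I_O\Big(y^2+\sum_{|k|\le1}|h_k|^2\Big)\Big).$$
After multiplication by $N/x^2$ every term is negligible. For the first, $Nm^{3-p}/x^2\lesssim(x/m)^{p-2}$. For the last, use H\"older's inequality and (\ref{mom}) with some $q\in]2,p[$. By (G2), the Gaussian array can be replaced by the values of a Kiefer process, at a cost $x$.

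If no block is of class $0$, then for $t\in\mathcal T$ the sums $S_i(t)$ move by at most $2\lambda y_0+s_k\le2x$ inside block $k$. Outside negligible probability, the corresponding Gaussian fluctuations are all $\lesssim m^{1/2}$. This proves the theorem when $\Pi$ only involves indices $i\le-Lm$.

In general, apply this case to the sequence shifted by $Lm$, and use an independent Kiefer process on $[0,Lm]$. On that time interval, outside negligible probability, both processes are $\lesssim y_0$ on $\mathcal T$, since $L\p(s_0>y_0)$ is negligible. $\diamond$

\subsection{Proof of Theorem \ref{main}}\label{glue}

After scaling we may assume that $\E|W_0|\le1$. For each large $\ell$, apply Theorem \ref{finite} to the observations with indices in $]2^\ell,2^{\ell+1}]$, with some $x=x_\ell$ and with $\Pi=(Y_i,W_i)_{1\le i\le2^\ell}$. Realize the resulting process $K^{(\ell)}$ as a function of $(Y_i,W_i)_{1\le i\le2^{\ell+1}}$ and of a new uniform variable. It is independent of $\Pi$ and of the earlier uniform variables, taken together. Hence it is independent of the earlier $K^{(\ell')}$. The concatenation of these pieces, after an independent initial piece, is thus a Kiefer process. If $\sum\Delta_{2^\ell}(x_\ell)<\infty$, the Borel--Cantelli lemma gives
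$$\mathcal D_n=O\Big(\sum_{2^\ell\le n}x_\ell\Big)\quad\text{a.s.}$$

\noindent{\bf Item 1.} Since $2<p<p+1$, we have $\sum_\ell2^\ell\varphi(z2^{-\ell/p})\le Cz^p$. Therefore $\sum\Delta_{2^\ell}(2^{\ell/p})\le CM_p$. Also $\Delta_n(\epsilon x)\le\epsilon^{-p-1}\Delta_n(x)$ for $\epsilon\le1$. So we can take $x_\ell=\epsilon_\ell2^{\ell/p}$, with $\epsilon_\ell\to0$ slowly enough.

\smallskip\noindent{\bf Item 2.} Here $\Delta_n(x)\le C\Lambda_pnx^{-p}$, and we take $x_\ell^p=2^\ell\ell(\log\ell)^{1+\varepsilon}$.

\smallskip\noindent{\bf Item 3.} Choose $m=[C\log n]$ with $\sum_{i\ge m}\alpha(i)\le n^{-3}$. Apply Proposition \ref{coupling} to $\xi_k=(2m)^{-1}\sum_{i\in I_k}X_i$, with $A_0=\emptyset$, $N=\lceil n/m\rceil$ and $L=[C\log n]$. Then $N\|4m^2\Sigma_0-m\mathbf C\|_\op\le C$, so (G2) applies. The first $L$ blocks and the fluctuations inside blocks contribute at most $C(\log n)^2$. We get a Kiefer process independent of $\Pi$ with $\p(\mathcal D_n>C(\log n)^{d+9})\le C/n$, and we concatenate as above. $\diamond$

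\subsection{Proof of Theorem \ref{dyn}}

Let $p=1/\gamma$, $T=T_\gamma$ and $e_i=\I_{T^i\ge1/2}$. Proposition 1.16 of Dedecker, Gou\"ezel and Merlev\`ede (2010) states that
\begin{equation}\label{DGM}
|\Cov_\nu(f,g\circ T^k)|\le Ck^{1-p}\|df\|\,\|g\|_\infty,
\end{equation}
where $\|df\|$ is the variation of $f$. Let $\mathcal C$ be the cone of nonnegative nonincreasing functions $g$ on $]0,1]$ such that $x^{1+\gamma}g(x)$ is nondecreasing. By Liverani, Saussol and Vaienti (1999), the density $h$ of $\nu$ belongs to $\mathcal C$ and satisfies $C^{-1}\le h\le Cx^{-\gamma}$, and $\{e_0=\dots=e_{k-1}=0\}\subset[0,Ck^{-p}]$. This last set therefore has measure $O(k^{1-p})$. By (\ref{DGM}), $\Gamma$ converges, and the variance of $K(t,1)-K(t',1)$ is at most $C\sum_{k\ge1}\min(|t-t'|^{1-\gamma},k^{1-p})$. So (G1) applies to $K$.

We first show that, for $A\in\sigma(e_0,\dots,e_{i-1})$ and any Borel set $B$,
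\begin{equation}\label{symb}
|\nu(A\cap T^{-i-k}B)-\nu(A)\nu(B)|\le Ck^{1-p}.
\end{equation}
On each branch, $T'$ and $(Tx/x)^{1+\gamma}/T'(x)$ are nondecreasing. Hence each of the two terms of the transfer operator $P$ for Lebesgue measure preserves $\mathcal C$. Let $A_s=A\cap\{e_i=\dots=e_{i+s-1}=0,\ e_{i+s}=1\}$. Then $g_s=P^{i+s+1}(h\I_{A_s})$ has the form $g((1+x)/2)$ with $g\in\mathcal C$. So $g_s$ is nonincreasing and $g_s(0)\le4g_s(1)\le4\nu(A_s)$. It follows that $g_s/h$ has variation at most $C\nu(A_s)$. Apply (\ref{DGM}) to $g_s/h$, with lag $k-s-1$, for $s<k/2$. The other $A_s$ have total measure $O(k^{1-p})$. This proves (\ref{symb}).

In particular $(e_i)$ is strongly mixing at rate $k^{1-p}$. The Fuk--Nagaev inequality (Rio (2000), Theorem 6.2) then gives $\nu(e_0+\dots+e_{k-1}\le k\nu(e_0)/2)\le Ck^{1-p}$.

Partition $[0,1]$, up to a null set, into the cylinders which end at the $r$th symbol $1$. These are intervals of length at most $2^{-r}$. Let $Y_i^{(r)}$ be the right endpoint of the interval containing $T^i$. The variables $Y_j^{(r)}$, $j\le i$, are determined by the symbols up to time $i+k/2$, unless fewer than $r$ symbols $1$ occur between times $i$ and $i+k/2$. So the mixing coefficients of $Y^{(r)}$ are at most $Ck^{1-p}$ for $k\ge Cr$.

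Take $n=2^\ell$ and $r=c\ell$, with $c$ a large integer. For the sequence $Y^{(r)}$ and large $n$, we get $\Lambda_p\le Cr^{p-1}\le(\log n)^p$, and $\Delta_n(x)\le Cnx^{-p}$ for the values of $x$ allowed in Theorem \ref{finite}. If $t$ is an endpoint of the partition, then $\{Y_i^{(r)}\le t\}=\{T^i\le t\}$ a.s. Theorem \ref{finite} thus couples the empirical process of $T$ with its Kiefer process at these endpoints. For large $c$, the monotonicity bound and (G1) extend the estimate to all $t$.

The partitions are nested, so $Y_i^{(r')}$ is a function of $Y_i^{(r)}$ for $r'<r$. The construction of Section \ref{glue} therefore applies, with $\Pi=(Y_i^{(r)})_{1\le i\le2^\ell}$ and with $x_\ell$ as in Item 2. $\diamond$

\section{Appendix}

In this section constants are absolute. Let $(\omega_k)_{k\in\mathbb Z}$ be a stationary sequence in a Polish space, $\F_k=\sigma(\omega_i:i\le k)$ and $\E_k=\E(\cdot|\F_k)$. Let $H$ and $E$ be Euclidean spaces of arbitrary finite dimensions. Let $\xi_k=\xi(\omega_k)\in H$ be centered with $|\xi_k|\le1$, and put $U_k=\xi_1+\dots+\xi_k$. Let $A_k=\{\omega_k\in A\}$, and let $z_1,\dots,z_N$ be measurable maps into the unit ball of $E$ which vanish outside $A$. Set $\chi=|\xi_{-1}|+|\xi_0|+|\xi_1|+\I_{A_{-1}}$ and
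$$a=\alpha(\F_0,\sigma(\omega_i:i\ge2)),\qquad b=\E(\chi\I_{A_0})+\p(A_0)\E\chi .$$

\begin{Proposition}\label{coupling}
Let $\mathcal U$ be a finite nonempty subset of the unit ball of $H$. Let $L$ be an integer, larger than some absolute constant, with $N|\mathcal U|\le e^L$. Let $\Pi$ be an $\F_{-L}$-measurable random vector. There is a covariance operator $\Sigma_0$ with
$$\Big\|\Sigma_0-\sum_{|k|\le1}\E(\xi_0\otimes\xi_k)\Big\|_\op\le CLa$$
for which the following holds. One can construct a centered Gaussian random walk $T$ with step covariance $\Sigma_0$, i.i.d.\ copies $\omega'_1,\dots,\omega'_N$ of $\omega_0$, and standard Gaussian vectors $\zeta,\zeta'$ in $E$, such that $T$, $\omega'$ and $\Pi$ are independent and, outside probability $C(Na+Nb+e^{-L})$,
$$\max_{k\le N,\,u\in\mathcal U}|\langle u,U_k-T_k\rangle|\le CL^8\qquad\text{and}\qquad\sum_{k=1}^Nz_k(\omega_k)+\zeta=\sum_{k=1}^Nz_k(\omega'_k)+\zeta' .$$
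\end{Proposition}

We need three lemmas. Write $V^\circ=V-\E V$. By (\ref{cov}), if $V$ takes values in the unit ball of a Hilbert space and is a function of $(\omega_i)_{i\ge k+2}$, then
\begin{equation}\label{mix}
\E|\E_kV^\circ|\le18a .
\end{equation}

Let $P$ be a power series in $\theta_1,\dots,\theta_L\in H$. Write its part of degree $j$ in the symmetric form $\sum_{\mathbf i}\langle P_{\mathbf i},\theta_{i_1}\otimes\dots\otimes\theta_{i_j}\rangle$ and put
$$|P|_j=\sum_{\mathbf i}|P_{\mathbf i}|,\qquad\|P\|=\sum_{j<L}r^j|P|_j,\qquad r=\frac1{100L}.$$
Unless stated otherwise we discard the terms of degree at least $L$. Then $\|\cdot\|$ is a Banach algebra norm. For random $P$, so is $\|P\|_\infty=\sum_{j<L}r^j\operatorname{ess\,sup}|P|_j$. We use the same notation for series in a single variable $\theta$, whose coefficients are written $P_j$, and for $H$-valued series. Setting variables equal to each other, or to $0$, does not increase the norms. Also $\sum_i\|\nabla_iP\|\le100L^2\|P\|$. Identities between gradients are understood up to degree $L-2$. Define
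$$\mathcal G_\ell=\log\E_0\exp\sum_{i=1}^\ell\langle\theta_i,\xi_i\rangle,\qquad\mathcal K=\E(\mathcal G_L-\mathcal G_{L-1}),\qquad\bar{\mathcal K}(\theta)=\mathcal K(\theta,\dots,\theta).$$
For $\ell\le L$ we have $\|\mathcal G_\ell\|_\infty\le-\log(2-e^{1/100})\le1/90$.

\begin{Lemma}\label{local}
$\E\|\mathcal G_L-\mathcal G_{L-1}-\mathcal K\|\le Ca$.
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{local}.}
The coefficients of $\mathcal G_L-\mathcal G_{L-1}$ are indexed by the tuples $\mathbf i\in\{1,\dots,L\}^j$ which contain $L$. They equal $1/j!$ times the conditional cumulant
$$\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{B\in\pi}\E_0\xi_B,\qquad\xi_B=\bigotimes_{s\in B}\xi_{i_s}.$$
Here $\pi$ runs over the partitions of $\{1,\dots,j\}$, and the factors are put back in their natural order. Since $j<L$, some $t\in\{1,\dots,L-1\}$ does not occur in $\mathbf i$. Split each $B$ into $B^-$ and $B^+$, according to whether $i_s<t$ or $i_s>t$. By (\ref{mix}) with $k=t-1$, replacing $\E_0\xi_B$ by $\E_0\xi_{B^-}\otimes\E\xi_{B^+}$ costs at most $18a$ in $\mathbb L^1$.

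After all these replacements the expression is deterministic. Indeed, it is the unconditional cumulant if no index is below $t$. Otherwise it is a mixed cumulant of two independent families, which is $0$. As $\sum_\pi|\pi|!\le2^jj!$, the expectation in the lemma is at most $Ca\sum_j(2Lr)^j$. $\diamond$

\medskip
Now introduce, in one variable,
$$G_k=\log\E_ke^{\langle\theta,U_L\rangle}\quad(k=0,1),\qquad g_k=\log\E_ke^{\langle\theta,\xi_{k+1}+\dots+\xi_{k+L-1}\rangle},$$
and the stationary martingale differences $d_k=(\E_k-\E_{k-1})(\xi_k+\dots+\xi_{k+L-1})$, which satisfy $|d_k|\le2L$. Since $G_1=\langle\theta,\xi_1\rangle+g_1$, stationarity gives $\bar{\mathcal K}=\E(G_0-g_0)=\E(G_0-G_1)$. Hence $\bar{\mathcal K}$ has no term of degree $0$ or $1$, and
$$\nabla\bar{\mathcal K}(\theta)=\Sigma_0\theta+\sum_{i=2}^{L-2}\kappa_i\,\theta^{\otimes i},\qquad\text{where }\Sigma_0=\E(d_1\otimes d_1).$$
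Here $\kappa_i$ is a symmetric tensor, viewed as a map from $H^{\otimes i}$ to $H$. The operator $\Sigma_0$ is also the expectation of the difference between the covariances of $U_L$ and of $U_{L-1}$ given $\F_0$. Expanding and using (\ref{mix}) gives the bound on $\Sigma_0$ in the proposition.

The rest of the proposition is trivial if $Na>1$. So assume that $Na\le1$, and set
$$\epsilon=L^2/N,\qquad\Sigma=\Sigma_0+\epsilon I,\qquad|w|_\Sigma=|\Sigma^{1/2}w|,\qquad\delta=10^4L^2 .$$
Then $\epsilon\ge\max(L^2a,e^{-L})$, and the spectrum of $\Sigma^{1/2}$ lies in $[\sqrt\epsilon,3L]$.

\begin{Lemma}\label{key}
For $\rho>0$, let $\mathcal A_\rho=\min(\delta^{-1},\rho^{1/2}\Sigma^{-1/4})$, in the sense of functional calculus. For $2\le i\le L-2$ and $w\in H$,
$$r^i\,|\mathcal A_\rho^{\otimes i}\kappa_i^*w|\le CL^2\delta^{2-i}\rho\,|w|_\Sigma .$$
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{key}.}
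\emph{A seminorm.} View a random tensor $B\in H\otimes H'$ as a map from $H'$ to $H$. Let $[B]$ be the supremum of the $\mathbb L^2$ norm of the nuclear norm of $\mathsf TB$, over all deterministic linear maps $\mathsf T$ from $H$ to a Euclidean space with $|\mathsf T\Sigma^{1/2}|\le1$. The following properties are immediate.
\begin{itemize}
\item[(a)] Conditional expectations and contractions of $H'$ do not increase $[B]$. Moreover $[B\otimes V]\le[B]\operatorname{ess\,sup}|V|$.
\item[(b)] $[B]\le\epsilon^{-1/2}\|B\|_2$. If $B\in H$ and $\E(B\otimes B)\le c^2\Sigma$, then $[B]\le c$.
\item[(c)] $\|B^*w\|_2\le[B]\,|w|_\Sigma$, and $\|\langle B,\mathsf T\rangle\|_2\le[B]\,|(\Sigma^{1/2}\otimes I)\mathsf T|$ for deterministic $\mathsf T\in H\otimes H'$.
\end{itemize}
For an $H$-valued random series, put $[P]=\sum r^j[P_j]$. Then $[PP']\le[P]\,\|P'\|_\infty$ for scalar $P'$. By (b) and the Cauchy--Schwarz inequality, $[P]^2\le\epsilon^{-1}\|P\|_\infty\E\|P\|$.

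\smallskip\emph{A formula for $\nabla\bar{\mathcal K}$.} Let $D=\E_LU_{L+1}-\E_0U_{L+1}$. By (\ref{mix}), its $k$th martingale increment differs from $d_k$ by at most $CL\sqrt a$ in $\mathbb L^2$. Hence $\E(D\otimes D)\le CL\Sigma$ and $[D]\le C\sqrt L$. With $\mathcal R=\exp(\langle\theta,U_L\rangle-G_1)$, we have
$$\nabla G_1=\E_1(U_L\mathcal R)=\E_0U_{L+1}-\E(\xi_{L+1}\mathcal R)+\Theta,\qquad\Theta:=\E_1(D\mathcal R)-\big(\E_1(\xi_{L+1}\mathcal R)\big)^\circ .$$
Up to a time shift, $\E_1(\xi_{L+1}\mathcal R)$ is $\nabla_L(\mathcal G_L-\mathcal G_{L-1})(\theta,\dots,\theta,0)$. By Lemma \ref{local}, its centered version $P$ satisfies $\E\|P\|\le CL^2a\le C\epsilon$, and clearly $\|P\|_\infty\le C$. Therefore $[\Theta]\le C\sqrt L$. Also $\|\Theta\|_\infty\le CL$. Note that $\nabla G_1-\Theta$ is $\F_0$-measurable, and that its coefficients of positive degree are deterministic.

Let $J=e^{G_1-G_0}-1$. Then $\E_0J=0$, $\|J\|_\infty\le1$, $J_0=0$ and $J_1=d_1$. From $\nabla G_0=\E_0((1+J)\nabla G_1)$ we get
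\begin{equation}\label{ident}
\nabla G_0-\E_0\nabla G_1=\E_0(J\Theta),\quad\nabla\bar{\mathcal K}=\E(J\Theta),\quad\nabla J=(1+J)\big(\Theta-\E_0((1+J)\Theta)\big).
\end{equation}
The last identity gives $[\nabla J]\le C\sqrt L$, and so $\sum r^j[J_j]\le CL^{-1/2}$.

Let $P_s$ be the spectral projection of $\Sigma^{1/2}$ on $[0,s]$. For random vectors $V,V'$,
\begin{equation}\label{CS}
|\E(V\otimes V')|\le\|\E(V\otimes V)\|_\op^{1/2}\,\|V'\|_2 .
\end{equation}
Let $\mathsf P$ be a tensor product of $j$ orthogonal projections, one of which is $P_s$. By (\ref{CS}), (c) and the symmetry of $J_j$,
\begin{equation}\label{twod}
|\E(\mathsf PJ_j\otimes V')|\le s\,[J_j]\,\|V'\|_2 .
\end{equation}

\smallskip\emph{The main estimate.} We claim that, for powers of two $s,s'$ with $\sqrt\epsilon\le s'\le s\le6L$,
\begin{equation}\label{band}
r^i\,|(P_s\otimes P_{s'}^{\otimes(i-1)})\kappa_i^*w|\le C\sqrt{Lss'}\,|w|_\Sigma .
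\end{equation}
By (\ref{ident}), $\kappa_i^*w$ is the average of $\sum_{j=1}^i\E(J_j\otimes\Theta_{i-j}^*w)$ over the permutations of the $i$ factors. By (\ref{twod}), the terms in which some $P_{s'}$ acts on $J_j$ contribute at most $Cs'|w|_\Sigma$ to the left side of (\ref{band}). The only other term has $j=1$, with $P_s$ acting on $d_1$. Since $i\ge2$ and $\E d_1=0$, it equals $\E(P_sd_1\otimes\psi_1)$, where
$$\psi_k=P_{s'}^{\otimes(i-1)}\big((\nabla g_k)^\circ_{i-1}\big)^*w,\qquad r^{i-1}\|\psi_k\|_2\le C\sqrt L\,|w|_\Sigma .$$
Let $\ell=s/s'$ and $M=\sum_{k=0}^{\ell-1}(1-k/\ell)d_{-k}$. Stationarity and summation by parts yield
\begin{equation}\label{abel}
\E(P_sd_1\otimes\psi_1)=\frac1\ell\,\E\Big(\sum_{k=1}^\ell P_sd_{-k}\otimes\psi_0\Big)+\E\big(P_sM\otimes(\psi_0-\E_0\psi_1)\big).
\end{equation}
By (\ref{CS}), the first term has norm at most $s\ell^{-1/2}\|\psi_0\|_2$.

For the second term, (\ref{ident}) shows that, in positive degrees,
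$$\nabla g_0-\E_0\nabla g_1=\E_0(J\Theta)-\nabla\bar{\mathcal K}-\nabla(G_0-g_0)^\circ .$$
The deterministic term disappears because $\E M=0$. Let $t=10L^{3/2}\ell^{1/2}$. The Azuma inequality in Hilbert spaces (Pinelis (1994)) gives $\p(|M|>t)\le2\exp(-t^2/(8L^2\ell))\le2e^{-12L}$. After multiplication by $r^{i-1}$, the remaining contributions are bounded as follows.
\begin{itemize}
\item On the $\F_0$-measurable event $\{|M|\le t\}$, the term $\E_0(J\Theta)$ gives at most $Cts'|w|_\Sigma$. This is (\ref{twod}), with $M\I_{|M|\le t}$ included in $V'$.
\item On the same event, the term $\nabla(G_0-g_0)^\circ$ gives at most $CtL^2a|w|\le Ct\epsilon|w|$, by Lemma \ref{local}.
\item On $\{|M|>t\}$, the two terms give at most $CL^3\ell e^{-12L}|w|\le C\epsilon|w|$, since $|M|\le2L\ell$.
\end{itemize}
As $\epsilon|w|\le s'|w|_\Sigma$, the norm of (\ref{abel}) multiplied by $r^i$ is at most
$$Cr\big(L^{1/2}s\ell^{-1/2}+L^{3/2}s'\ell^{1/2}\big)|w|_\Sigma\le C\sqrt{Lss'}\,|w|_\Sigma .$$
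This proves (\ref{band}).

Finally, expand $\kappa_i^*w$ in an eigenbasis of $\Sigma^{1/2}$. By symmetry, at the cost of a factor $i$ in the squared norm, keep only the multi-indices whose first eigenvalue is the largest. Group them according to the dyadic intervals $]s/2,s]$ and $]s'/2,s']$ which contain the first eigenvalue and the largest of the others. There are at most $CL^2$ mutually orthogonal groups. On each of them $\mathcal A_\rho^{\otimes i}\le2\delta^{2-i}\rho/\sqrt{ss'}$. So the lemma follows from (\ref{band}). $\diamond$

\begin{Lemma}\label{HJ}
Let $G$ be a random vector with a density in a Euclidean space, and let $\mathsf n$ be a norm on that space. Let $q$ and $v$ be integrable, with $\E(f(G)q)=\E\langle\nabla f(G),v\rangle$ for all bounded Lipschitz $f$. Put $f_s(x)=\sup\{f(x+y):\mathsf n(y)\le s\}$. Then, for Lipschitz $f$ with values in $[0,1]$,
$$\E\big(f(G)(1+q)\big)\le\E f_1(G)+\E(|q|+\mathsf n(v)-1)_+ .$$
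\end{Lemma}

\noindent{\bf Proof of Lemma \ref{HJ}.}
The function $(s,x)\mapsto f_s(x)$ is Lipschitz and nondecreasing in $s$, and $f_s(x+y)\le f_{s+\mathsf n(y)}(x)$. So $\langle\nabla f_s,y\rangle\le\mathsf n(y)\,\partial_sf_s$ at every point of differentiability. Hence, for almost every $s\in[0,1]$,
\begin{align*}
\frac d{ds}\E\big(f_s(G)(1+(1-s)q)\big)&=\E\big(\partial_sf_s(G)(1+(1-s)q)-\langle\nabla f_s(G),v\rangle\big)\\
&\ge-\E\big(\partial_sf_s(G)\,(|q|+\mathsf n(v)-1)_+\big).
\end{align*}
Integrate in $s$ and use $\int_0^1\partial_sf_s\,ds\le1$. $\diamond$

\medskip\noindent{\bf Proof of Proposition \ref{coupling}.}
We work in the space $H^N$ of paths $(x(\tau))_{1\le\tau\le N}$. For $i\in\mathbb Z$ and $y\in H$, let $\mathsf B_iy=(\I_{\tau\ge i}\,y)_\tau$.

\smallskip\emph{Step 1: smoothing.} Let $n_1$ be the least integer with $2^{n_1-1}\ge N$. Attach independent standard Gaussian vectors $\gamma_I\in H$ to the dyadic subintervals $I$ of $\{1,\dots,2^{n_1-1}\}$. Let $\mathbf g$ be the sum of the path $\tau\mapsto\delta\sqrt{n_1}\sum_{I\ni\tau}\gamma_I$ and of an independent Gaussian walk with step covariance $\epsilon I$. Each $\langle u,\mathbf g(\tau)\rangle$, $u\in\mathcal U$, has variance at most $CL^6$. So all of them are at most $CL^4$ in absolute value, outside probability $e^{-L}$.

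Let $N_1,\dots,N_N$ be Gaussian with covariance $\Sigma_0$. Take these, $\mathbf g$, $\zeta$, $\omega'$ and $\omega$ independent. Define
$$\mathbf g_k=\mathbf g+\sum_{i>k}\mathsf B_iN_i,\qquad\mathbf x_k=\sum_{-L<i\le k}\mathsf B_i\xi_i,$$
$$V_{k,l}=\Big(\mathbf x_k+\mathbf g_k,\ \sum_{1\le i\le l}z_i(\omega_i)+\sum_{i>l}z_i(\omega'_i)+\zeta,\ \Pi\Big).$$
We go from $V_{N,N}$ to $V_{0,0}$ in $2N$ moves. We decrease $l$ by one if $l>\max(k-L,0)$, and otherwise we decrease $k$ by one.

Let $|\cdot|_\cm$ be the Cameron--Martin norm of the vector $\mathbf g_k$ under consideration, extended to tensors. A final segment of $\{1,\dots,2^{n_1-1}\}$ is a disjoint union of at most $n_1$ dyadic intervals. Hence $|\mathsf B_iy|_\cm\le|y|/\delta$. By convexity, the same bound holds for $(c(\tau)y)_\tau$ if $c$ is nondecreasing with values in $[0,1]$.

For a polynomial $P(\vartheta)$ on $H^N$ and a bounded function $f$, Gaussian integration by parts gives $P(\nabla)\E f(x+\mathbf g_k)=\E(f(x+\mathbf g_k)\,\mathcal I(P))$. Here $\mathcal I(P)$ is a sum of Hermite polynomials of $\mathbf g_k$, and its component of degree $j$ has $\mathbb L^2$ norm $\sqrt{j!}\,|P_j|_\cm$. By Nelson's hypercontractive inequality, if $\deg P\le2L$,
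\begin{equation}\label{hyper}
\|\mathcal I(P)\|_{2L}\le\|P\|_*:=\sum_j(2L)^j|P_j|_\cm .
\end{equation}
The norm $\|\cdot\|_*$ is submultiplicative. Suppose that $P$ is obtained from a series $P'$ in $\theta_1,\dots,\theta_L$ by substituting for each $\theta_i$ a convex combination of the $\mathsf B_j^*\vartheta$. Then $|P_j|_\cm\le\delta^{-j}|P'|_j$. In particular $\|P\|_*\le\|P'\|$ if $\deg P'<L$.

Below, $f$ is a Lipschitz function with values in $[0,1]$.

\smallskip\emph{Step 2: decreasing $l$.} We show that
\begin{equation}\label{markstep}
|\E f(V_{k,l})-\E f(V_{k,l-1})|\le C(a+b).
\end{equation}
Integrate first over $(\mathbf g_k,\zeta)$. The resulting function is $1$-Lipschitz for the Cameron--Martin norm of this pair. From both expectations subtract the one in which $z_l$ is replaced by $0$. The two integrands then vanish outside $A_l$ and outside $\{\omega'_l\in A\}$ respectively. So deleting $\xi_{l-1},\xi_l,\xi_{l+1}$ and $z_{l-1}$, where present, costs at most $Cb$.

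By the Cameron--Martin formula, the value of the smoothed function at $x+y$ is the scalar product, in Gaussian $\mathbb L^2$, of $f(x+\cdot)$ with a function which depends only on $y$ and has norm $\exp(|y|_\cm^2/2)$. Apply this and (\ref{mix}) first to $y=\sum_{i=l+2}^k\mathsf B_i\xi_i$, whose norm is at most $L/\delta\le1$, and then to $y=z_l(\omega_l)$. Each is replaced by an independent copy, at a cost $Ca$. The two expressions then coincide, which proves (\ref{markstep}).

\smallskip\emph{Step 3: decreasing $k$, the expansion.} Here $l=\max(k-L,0)$. Given $\F_{k-L}$, $\omega'$ and $\zeta$, the last two coordinates of $V_{k,l}$ are fixed, and we omit them. Put
$$\mathcal N=\mathcal K-\tfrac12\langle\theta_L,\Sigma_0\theta_L\rangle,\qquad\Xi=\sum_{j\ge0}\frac{\mathcal N^j}{(j+1)!}\quad\text{(truncated below degree $L$)}.$$
Then $\|\mathcal N\|\le1/40$ and $\|\Xi\|\le2$. Consider, without truncating the products,
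$$\mathcal E=\E_0e^{\sum_{i\le L}\langle\theta_i,\xi_i\rangle}-\E_0e^{\sum_{i<L}\langle\theta_i,\xi_i\rangle}\;e^{\langle\theta_L,\Sigma_0\theta_L\rangle/2}\,(1+\mathcal N\Xi).$$
Below degree $L$, this is $e^{\mathcal G_{L-1}}(e^{\mathcal G_L-\mathcal G_{L-1}}-e^{\mathcal K})$. So $\E\|\mathcal E\|\le Ca$ by Lemma \ref{local}. For the higher degrees, let $c=\sqrt3e^3/\delta$. Each of the factors $P$ occurring in $\mathcal E$ satisfies $\sum\sqrt{j!}\,c^j|P|_j\le C$. Indeed these sums are at most $\sum(Lc)^j/\sqrt{j!}$, $\sum(2Lc)^{2j}$ and $1+\|\mathcal N\|\|\Xi\|$ respectively. Since $j!\le3^jj_1!j_2!j_3!$ when $j=j_1+j_2+j_3$, we obtain
$$\E\sum_{j\ge0}\sqrt{j!}\,\delta^{-j}|\mathcal E|_j\le C(a+e^{-3L}).$$

Shift time by $k-L$ and substitute $\theta_i=\mathsf B_{k-L+i}^*\vartheta$. Apply the operator $\mathcal E(\nabla)$ to the entire function $x\mapsto\E f(x+\mathbf g_k)$, at the point $\mathbf x_{k-L}$. All series converge absolutely. The exponentials of linear forms act as translations, and the Gaussian factor turns $\mathbf g_k$ into $\mathbf g_{k-1}$. Thus
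\begin{equation}\label{expand}
\big|\E f(V_{k,l})-\E\big(f(V_{k-1,l})(1+q)\big)\big|\le C(a+e^{-3L}),\qquad q=\mathcal I(\mathcal N\Xi).
\end{equation}
Here and in Step 4, $\mathcal I$ and $|\cdot|_\cm$ refer to $\mathbf g_{k-1}$. By (\ref{hyper}), $\|q\|_{2L}\le1/20$.

\smallskip\emph{Step 4: decreasing $k$, the transport.} We write $\mathcal N=\langle\vartheta,\mathcal V(\vartheta)\rangle$ for an $H^N$-valued polynomial $\mathcal V=\mathcal V'+\mathcal V''$ of degree less than $L$, such that
\begin{equation}\label{vel}
\|\langle u,\mathcal V(\tau)\rangle\|_*\le\frac{CL^7}{1+|\tau-k|}\qquad(|u|\le1,\ 1\le\tau\le N).
\end{equation}
First, $\mathcal K(\theta_1,\dots,\theta_L)-\bar{\mathcal K}(\theta_L)=\langle\vartheta,\mathcal V'\rangle$ with
$$\mathcal V'=\sum_{i<L}(\mathsf B_{k-L+i}-\mathsf B_k)\int_0^1\nabla_i\mathcal K\big((t\theta_j+(1-t)\theta_L)_j\big)\,dt .$$
The polynomial $\langle u,\mathcal V'(\tau)\rangle$ vanishes unless $k-L<\tau<k$, and its norm is at most $CL^2$. So it satisfies (\ref{vel}).

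Next, define $\mathsf C_\rho:H\to H^N$ by
$$(\mathsf C_\rho y)(\tau)=\I_{\tau\ge k}\min\big(1,\rho(\tau-k+1)\Sigma^{1/2}\big)y .$$
Then $\mathsf C_0=0$ and $\mathsf C_{e^L}=\mathsf B_k$. Therefore $\bar{\mathcal K}(\theta_L)-\frac12\langle\theta_L,\Sigma_0\theta_L\rangle=\langle\vartheta,\mathcal V''\rangle$ with
$$\mathcal V''=\int_0^{e^L}(\partial_\rho\mathsf C_\rho)\sum_{i=2}^{L-2}\kappa_i(\mathsf C_\rho^*\vartheta)^{\otimes i}\,d\rho .$$
The components of $\mathbf g_{k-1}$ in an eigenbasis of $\Sigma$ are independent. The component with eigenvalue $\sigma^2$ contains a random walk with steps of variance $\sigma^2$ at times $k,\dots,N$. The increments of the corresponding profile of $\mathsf C_\rho$ lie in $[0,\rho\sigma]$ and have sum at most $1$, so its squared Cameron--Martin norm is at most $\rho/\sigma$. Together with Step 1, this gives $|\mathsf C_\rho y|_\cm\le|\mathcal A_\rho y|$.

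For $\tau<k$ we have $\mathcal V''(\tau)=0$. Otherwise put $t=\tau-k+1$ and $w_\rho=t\Sigma^{1/2}\I_{\{\rho t\Sigma^{1/2}<1\}}u$. Then $|w_\rho|_\Sigma\le\min(\rho^{-2}t^{-1},9L^2t)$. By Lemma \ref{key},
$$\|\langle u,\mathcal V''(\tau)\rangle\|_*\le CL^2\sum_{i\ge2}\Big(\frac{2L}r\Big)^i\delta^{2-i}\int_0^{e^L}\rho\,|w_\rho|_\Sigma\,d\rho\le CL^6\cdot\frac Lt .$$
For the last inequality, split the integral at $e^{-2L}$ and use $t\le e^L$. This proves (\ref{vel}).

Put $v=\mathcal I(\mathcal V\Xi)$. The pair $(q,v)$ satisfies the hypothesis of Lemma \ref{HJ} with $G=\mathbf g_{k-1}$. By (\ref{hyper}) and (\ref{vel}), $\|\langle u,v(\tau)\rangle\|_{2L}\le c_{k,\tau}:=CL^7/(1+|\tau-k|)$. Define the norm
$$\mathsf n_k(x)=\max_{u\in\mathcal U,\,\tau\le N}\frac{|\langle u,x(\tau)\rangle|}{10\,c_{k,\tau}}+\iota|x| .$$
Since $(N|\mathcal U|)^{1/(2L)}\le e^{1/2}$, we have $\|\mathsf n_k(v)\|_{2L}\le1/5$ if $\iota>0$ is small enough. Hence $\E(|q|+\mathsf n_k(v)-1)_+\le4^{-2L}$. Apply Lemma \ref{HJ} conditionally on everything but $\mathbf g_{k-1}$. With (\ref{expand}), this gives
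\begin{equation}\label{lightstep}
\E f(V_{k,l})\le\E\tilde f(V_{k-1,l})+C(a+e^{-2L}),
\end{equation}
where $\tilde f$ is the supremum of $f$ over the translations of the first coordinate by the unit ball of $\mathsf n_k$. The function $\tilde f$ is again Lipschitz, with values in $[0,1]$.

\smallskip\emph{Step 5: conclusion.} Let $\mathcal B$ be the Minkowski sum of these $N$ unit balls. It is compact and symmetric. For $x\in\mathcal B$ and $u\in\mathcal U$, we have $|\langle u,x(\tau)\rangle|\le10\sum_kc_{k,\tau}\le CL^8$. Chain (\ref{markstep}) and (\ref{lightstep}), and let $f$ decrease to the indicator of a closed set $\mathcal O$. We obtain
$$\p(V_{N,N}\in\mathcal O)\le\p\big(V_{0,0}\in\mathcal O+\mathcal B\times\{0\}\times\{0\}\big)+C(Na+Nb+e^{-L}).$$
By Theorem 11 of Strassen (1965), the two vectors can be coupled so that their difference lies in $\mathcal B\times\{0\}\times\{0\}$ outside probability $C(Na+Nb+e^{-L})$. The restrictions of the two laws to the exceptional event have the same $\Pi$-marginal. Recoupling them conditionally on $\Pi$, we may assume that the $\Pi$-coordinates always agree.

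Now realize on each side the variables from which the vector was built, and let $T_k=N_1+\dots+N_k$ on the side of $V_{0,0}$. On that side $T$, $\omega'$ and $\Pi$ are independent. On both sides the additional terms $\mathbf x_0$ and $\mathbf g$ are at most $CL^4$ in the directions of $\mathcal U$, outside probability $e^{-L}$. The proposition follows. $\diamond$

\end{document}
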